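\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{ex}{Example}

\newcommand{\E}{\operatorname{\mathsf{E}}}
\newcommand{\PP}{\operatorname{\mathsf{P}}}
\newcommand{\Var}{\operatorname{\mathsf{Var}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\tPi}{\tilde\Pi}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\dd}{\mathrm{d}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{The exact form of Talagrand's inequality\\
via martingale domination}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Z$ be the supremum of a family of sums of independent zero-mean
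random variables, with summands at most $1$ and with the variances of the
sums at most $\si^2$. Given $\si$ and $\E Z$, the exact upper bound on
$\E e^{\la(Z-\E Z)}$ is found for every $\la>0$. It is given by the centered
Poisson distribution with variance
$\frac14\big(\si+\sqrt{\si^2+4\E Z}\big)^2$. The summands need not be
identically distributed, and for summands in $[-1,1]$ the same bound holds
for the left tail. For empirical processes, a comparison of positive-part
moments restores the factor missing from exponential tail bounds, at the
cost of an arbitrarily small increase in the variance.
\end{abstract}

\section{Introduction}\label{intro}

The formulas of Pinelis \cite{positive} for the positive-part moments
$\E X_+^p$ of a random variable (r.v.) $X$ were designed to evaluate solutions
of extremal problems. The central such problem is to find the worst
distribution of a sum of independent r.v.'s that are bounded from above.
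For a single sum the answer is a Poisson distribution or, given third moments
as well, its convolution with a Gaussian one. See
\cite{bennett,hoeffding,pin-utev} for exponential moments and
\cite{bentkus,pin-hoeff} for positive-part moments.

In statistics and in the study of random vectors one usually has to control
many sums at once. Let $X_1,\dots,X_n$ be independent random elements, and
let $\F$ be a nonempty countable set of $n$-tuples $f=(f_1,\dots,f_n)$ of
measurable functions with
\begin{equation}\label{eq:class}
 f_i\le1\quad\text{and}\quad \E f_i(X_i)=0\quad\text{for all }i.
\end{equation}
Put
\[
 S_f:=\sum_{i=1}^nf_i(X_i),\quad Z:=\sup_{f\in\F}S_f,\quad
 m:=\E Z,\quad \si^2:=\sup_{f\in\F}\Var S_f ,
\]
so that $0\le m\le n$. By the \emph{i.i.d.\ case} we mean that the $X_i$'s are
identically distributed and $f_1=\dots=f_n$ for every $f\in\F$.

Talagrand \cite{tal96} discovered that $Z-m$ obeys Bennett's inequality up to
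universal constants in the exponent, however large $\F$ may be. The search for
the best form of his inequality was pursued mainly by the entropy method
\cite{ledoux,massart,rio02,bousquet,klein-rio}. Write
$h(u):=(1+u)\ln(1+u)-u$ and $v_0:=\si^2+2m$. Bousquet \cite{bousquet} proved
that
\[
 \PP(Z-m\ge x)\le e^{-v_0h(x/v_0)}\quad\text{in the i.i.d.\ case.}
\]
For general independent summands with $|f_i|\le1$, Klein and Rio
\cite{klein-rio} obtained, among other bounds,
\[
 \PP(Z-m\ge x)\le e^{-x^2/(2v_0+3x)},\qquad
 \PP(Z-m\le-x)\le e^{-\frac19v_0h(3x/v_0)} .
\]
Samson \cite{samson} derived related inequalities by infimum convolution.
In the i.i.d.\ case, Rio \cite{rio12} and Marchina \cite{marchina19} refined the
rate function in the large deviation range. Comparisons of generalized moments
were applied to suprema in \cite{marchina18}. As far as we know, it has remained
open whether Bousquet's bound holds outside the i.i.d.\ case, whether it holds
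for the left tail, and what the extremal distribution of $Z$ is.

These three questions are answered here, the last one in the sense of
exponential moments. The extremal distribution is Poisson for all $\si$ and $m$,
and its variance is strictly less than $v_0$ whenever $m>0$
(Theorem~\ref{th:main}). The proof does not use entropy. It bounds $Z$ pointwise
by a martingale, with a correction for the conditional variances
(Theorem~\ref{th:path}). The same construction applies to positive-part moments
(Theorem~\ref{th:pos}), and thus yields for empirical processes the ``missing
factor'' known for a single sum \cite{tal95,bentkus}.

Several ingredients come from elsewhere. Replacing the future observations by an
independent copy is the ``random playout'' of online learning \cite{cbs,rss}, and
pointwise inequalities were used to obtain martingale tail bounds in \cite{rs}.
Bounds on the exponential moment of a penalized supremum by an expected supremum
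were given by Vitale \cite{vitale} for Gaussian processes and by Augeri
\cite{augeri} for Bernoulli and exponential ones.

\section{Results}\label{results}

Assume \eqref{eq:class} and $0<\si<\infty$ throughout. Let $\Pi_a$ be a Poisson
r.v.\ with mean $a$, and let $\tPi_a:=\Pi_a-a$. Then
$\E e^{\la\tPi_a}=e^{a\phi(\la)}$, where $\phi(\la):=e^\la-1-\la$. Define
\begin{equation}\label{eq:v}
 v:=v(\si,m):=\Big(\frac{\si+\sqrt{\si^2+4m}}2\Big)^2 ,
\end{equation}
which is the positive root of the equation $v=\si\sqrt v+m$. One has
\[
 \si^2+m\le v\le\si^2+2m,
\]
and both inequalities are strict if $m>0$.

\begin{theorem}\label{th:main}
Take any $\la>0$.
\begin{enumerate}
\item[\emph{(I)}] One has
\begin{equation}\label{eq:right}
 \E e^{\la(Z-m)}\le\Big(\frac{ve^\la+ne^{-\la v/n}}{v+n}\Big)^n
 \le\E e^{\la\tPi_v}.
\end{equation}
\item[\emph{(II)}] If also $f_i\ge-1$ for all $f$ and $i$, then
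\begin{equation}\label{eq:left}
 \E e^{-\la(Z-m)}\le\E e^{\la\tPi_v}.
\end{equation}
\item[\emph{(III)}] For any $\si_*>0$ and $m_*\ge0$,
\[
 \sup\E e^{\la(Z-\E Z)}=\E e^{\la\tPi_{v(\si_*,m_*)}}
 \quad\text{and}\quad \sup\Var Z=v(\si_*,m_*),
\]
where the suprema are over all $n$, $(X_i)$ and $\F$ with $\si\le\si_*$ and
$m\le m_*$. They do not change if one allows only finite classes with
$|f_i|\le1$ in the i.i.d.\ case.
\end{enumerate}
\end{theorem}

Markov's inequality with $\la=\ln(1+x/v)$ now gives

\begin{corollary}\label{cor:tail}
For all $x>0$,
\begin{equation}\label{eq:tail}
 \PP(Z-m\ge x)\le e^{-vh(x/v)}\le\exp\Big\{-\frac{x^2}{2v+2x/3}\Big\}.
\end{equation}
If $|f_i|\le1$ for all $f$ and $i$, the same bounds hold for $\PP(Z-m\le-x)$.
\end{corollary}

\begin{remark}
If $\F$ has one element, then $v=\si^2$, and \eqref{eq:right} reduces to the
bounds of Hoeffding and Bennett. As $\si\downarrow0$ with $m$ fixed, $v\to m$,
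which is the variance factor known for self-bounding functions \cite{blm}.
By part (III), $v$ cannot be decreased in \eqref{eq:left} either (let
$\la\downarrow0$). For $m>0$, however, we do not claim that \eqref{eq:left} is
exact at each $\la$.
\end{remark}

Theorem~\ref{th:main} rests on a pointwise inequality, which allows arbitrary
constants to be added to the sums. Let $(\Psi,\Phi,\beta)$ be either of the
following triples, in which $\Psi$ and $\Phi$ are functionals of the
distribution of a square-integrable r.v.\ $\xi\le1$:
\begin{gather}
 \Psi(\xi)=\theta\E\xi^2,\qquad \Phi(\xi)=\frac{\theta\E\xi^2}{r(2-r)},\qquad
 \beta=\frac{2\theta}{2-r};\tag{Q}\label{eq:Q}\\
 \Psi(\xi)=\Phi(\xi)=\frac1\la\ln\E e^{\la(\xi-\E\xi)},\qquad
 \beta=e^\la-1.\tag{L}\label{eq:L}
\end{gather}
Here $\theta\ge0$, $r\in(0,1]$ and $\la>0$ are arbitrary. Put
$P_f:=\sum_i\Phi(f_i(X_i))$.

Let $\E_k$ denote the conditional expectation given $X_1,\dots,X_k$. Call a
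sequence $(\xi_1,\dots,\xi_n)$ of square-integrable r.v.'s \emph{admissible} if
each $\xi_k$ is a function of $X_1,\dots,X_k$ with $\xi_k\le1$ and
$\E_{k-1}\xi_k\ge0$. For such a sequence, let
\[
 M:=\sum_{k=1}^n(\xi_k-\E_{k-1}\xi_k),\qquad A:=\sum_{k=1}^n\Psi_{k-1}(\xi_k),
\]
where $\Psi_{k-1}$ is $\Psi$ with $\E_{k-1}$ in place of $\E$.

\begin{theorem}\label{th:path}
Let $\F$ be finite, and let $c_f$, $f\in\F$, be any real numbers. Then there is an
admissible sequence such that, almost surely,
\begin{equation}\label{eq:up}
 \max_f(c_f+S_f)\le\E\max_f\big(c_f+(1+\beta)S_f+P_f\big)+M-A .
\end{equation}
There is also an admissible sequence such that, almost surely,
\begin{equation}\label{eq:down}
 \max_f(c_f+S_f)\ge\E\max_f\big(c_f+(1-\beta)_+S_f-P_f\big)+M+A .
\end{equation}
If $f_i\ge-1$ for all $f$ and $i$, then both sequences can be taken with
$\xi_k\ge-1$.
\end{theorem}

With the triple \eqref{eq:L}, this transfers every exponential bound for a single
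sum to the supremum.

\begin{corollary}\label{cor:transfer}
For all $\la>0$,
\[
 \ln\E e^{\la Z}\le\sup_f\ln\E e^{\la S_f}+\la e^\la\,\E Z .
\]
For each $\la$, the coefficient $\la e^\la$ is the best possible.
\end{corollary}

Let us turn to positive-part moments. Suppose that
\[
 \rho^2:=\sum_{i=1}^n\sup_f\E f_i(X_i)^2<\infty,
\]
and put
\[
 \bar v:=v(\rho,m),\qquad b:=\frac{\rho\,\bar v}{2\sqrt{\bar v}-\rho}.
\]
It will be seen that $m\le\bar v-b\le2m$. In the i.i.d.\ case, $\rho=\si$ and
$\bar v=v$.

\begin{theorem}\label{th:pos}
Take any $\La>0$, and let $\theta:=\phi(\La)/\La$. Let $\EE$ be an exponential
r.v.\ with mean $1/\La$, independent of $Z$ and of $\tPi_b$. Then for all $p\ge2$
and $t\in\R$
\begin{equation}\label{eq:pos}
 \E\big(Z-m-\theta(\bar v-b)+\EE-t\big)_+^p\le\E\big(\tPi_b+\EE-t\big)_+^p .
\end{equation}
\end{theorem}

By \cite[Theorem~1]{positive}, the right-hand side of \eqref{eq:pos} equals
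\[
 \frac{\Gamma(p+1)}{2\pi i}\int_{\operatorname{Re}z=s}
 \frac{\La\,e^{b\phi(z)-tz}}{(\La-z)\,z^{p+1}}\,\dd z
 \quad\text{for any }s\in(0,\La).
\]

\begin{corollary}\label{cor:missing}
Take any $\eta\in(0,1]$, and let $w:=\bar v+\eta m$. Then for all $x>0$
\begin{equation}\label{eq:missing}
 \PP(Z-m\ge x)\le\frac{25}{\eta^{3/2}}\,\frac{\sqrt{w+x}}x\,e^{-wh(x/w)} .
\end{equation}
\end{corollary}

\begin{remark}
By Stirling's formula, $x^{-1}\sqrt{w+x}\,e^{-wh(x/w)}$ is within an absolute
constant factor of $\PP(\tPi_w\ge x)$ whenever $x\ge\sqrt w$ and $w+x$ is an
integer. So, \eqref{eq:missing} replaces the exponential bound on a Poisson tail
by that tail itself. Unlike Theorem~\ref{th:main}, this result is not final: we do
not know whether \eqref{eq:missing} holds with $w=v$ and an absolute constant.
\end{remark}

\section{Applications}\label{appls}

\begin{ex}
Let $X_1,\dots,X_n$ be independent zero-mean random vectors in a separable real
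Banach space, with $\|X_i\|\le1$, and let $S$ be their sum. Put $m:=\E\|S\|$ and
$\si^2:=\sup_{\|x^*\|\le1}\E x^*(S)^2$. Applying Corollary~\ref{cor:tail} to a
countable norming set of functionals, one gets
\[
 \PP\big(\big|\|S\|-m\big|\ge x\big)\le2e^{-vh(x/v)} .
\]
This covers weighted sums and sums of non-identically distributed random
matrices, which are outside the scope of Bousquet's inequality.
\end{ex}

\begin{ex}
Suppose that $\sum_i\E f_i(X_i)_+^3\le\varepsilon\si^2$ for some
$\varepsilon\in(0,1)$ and all $f$. Since
$\phi(\la y)\le\la^2y^2/2+(\phi(\la)-\la^2/2)y_+^3$ for $y\le1$,
Corollary~\ref{cor:transfer} gives
\[
 \ln\E e^{\la(Z-m)}\le(1-\varepsilon)\si^2\frac{\la^2}2
 +\varepsilon\si^2\phi(\la)+\la(e^\la-1)m .
\]
The first two terms form the Pinelis--Utev bound \cite{pin-utev}. They are the
log-Laplace transform of the Gaussian-plus-Poisson r.v.\ that motivated
\cite{positive}.
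\end{ex}

\begin{ex}
In the analysis of empirical risk minimization one wants the bound on each $S_f$
to depend on its own variance $\si_f^2:=\Var S_f$. Let $\F$ be finite, $\la>0$,
$s>0$ and $\theta:=\phi(\la)/\la$. Use \eqref{eq:up} with \eqref{eq:Q}, $r=1$ and
$c_f=-2\theta\si_f^2$, together with \eqref{eq:super} below. It follows that, with
probability at least $1-e^{-s}$,
\[
 S_f\le2\theta\si_f^2+\E\max_{g\in\F}\big((1+2\theta)S_g-\theta\si_g^2\big)
 +\frac s\la\quad\text{for all }f\in\F .
\]
No slicing of $\F$ according to the variance is needed.
\end{ex}

\section{Proofs}\label{proofs}

If finite classes increase to $\F$, then the corresponding $Z$, $m$, $\si$ and
$\rho$ increase to those of $\F$. Hence, by Fatou's lemma, it suffices to prove all
the inequalities for finite $\F$, which is assumed from now on.

We begin with two lemmas on single r.v.'s. The case $\ga=0$, $r=1$ of the first
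one is familiar from \cite{rio02,bousquet}. The presence of $\ga$ is what will let
us compare all the elements of $\F$ at once.

\begin{lemma}\label{lem:key}
Let $\xi\le1$ and $\tau\le1$ be square-integrable r.v.'s, and let $\ga\ge0$ be a
number, such that $\E\xi\ge0$, $\E\tau=0$ and $\tau\le\xi+\ga$. Then, for both
triples,
\[
 \Psi(\xi)\le\Phi(\tau)+\beta(\E\xi+\ga).
\]
\end{lemma}

\begin{proof}
Let $D:=\xi+\ga-\tau$, so that $D\ge0$ and $\E D=\E\xi+\ga$. Then
\[
 \E\xi^2=\E\xi\tau+\E\xi D-\ga\E\xi
 \le\frac r2\E\xi^2+\frac1{2r}\E\tau^2+\E D .
\]
Solving for $\E\xi^2$ gives the claim for \eqref{eq:Q}.

For \eqref{eq:L}, let $\E^*$ be the expectation with respect to the density
$e^{\la\xi}/\E e^{\la\xi}$. This density is at most $e^\la$, because $\xi\le1$ and
$\E e^{\la\xi}\ge1$. By Jensen's inequality,
\[
 \ln\E e^{\la\tau}-\ln\E e^{\la(\xi+\ga)}=\ln\E^*e^{-\la D}\ge-\la e^\la\E D .
\]
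The left-hand side equals $\la\big(\Phi(\tau)-\Psi(\xi)-\E D\big)$, and the claim
follows.
\end{proof}

The second lemma is known \cite{bennett,hoeffding,bentkus}. For $a\ge0$, let
$\zeta_a$ take the values $1$ and $-a$ with probabilities $\frac a{1+a}$ and
$\frac1{1+a}$. It has mean $0$ and variance $a$.

\begin{lemma}\label{lem:scalar}
Let $g\colon\R\to\R$ be a convex function with a convex derivative. If $U\le1$,
$\E U=0$ and $\E U^2\le a$, then $\E g(U)\le\E g(\zeta_a)\le\E g(\tPi_a)$.
\end{lemma}

\begin{proof}
We may assume that $a>0$. Let $q_1$ and $q_2$ be the polynomials of degree at most
$2$ that interpolate $g$ at the nodes $-a,-a,1$ and $-a,1,1$, respectively. The
divided differences of $g$ of orders $2$ and $3$ are nonnegative. Hence $q_1$ is
convex, $g\le q_1$ on $(-\infty,1]$, and $g\ge q_2$ on $[-a,\infty)$. Since
$\tPi_a\ge-a$,
\[
 \E g(U)\le\E q_1(U)\le\E q_1(\zeta_a)=\E g(\zeta_a)
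 =\E q_2(\tPi_a)\le\E g(\tPi_a).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:path}]
\emph{Step 0.}\quad Suppose that $\beta>1$. To get \eqref{eq:down}, take an $f$
maximizing $c_f-P_f$, and let $\xi_k:=f_k(X_k)$. Then $M=S_f$, and $A\le P_f$ by
Lemma~\ref{lem:key} with $\tau=\xi$ and $\ga=0$. So, in proving \eqref{eq:down} we
may assume that $\beta\le1$.

\emph{Step 1.}\quad Fix $k$ and real numbers $d_f$. Write $\tau_f:=f_k(X_k)$ and
$d:=\max_fd_f$. For any $\kappa>0$, let
\begin{equation}\label{eq:env}
 \ga_f:=\frac{d-d_f}\kappa,\qquad \xi:=\max_f(\tau_f-\ga_f).
\end{equation}
Then
\begin{equation}\label{eq:env2}
 \max_f(d_f+\kappa\tau_f)=d+\kappa\xi .
\end{equation}
All the $\ga_f$'s are nonnegative, and $\ga_{f^*}=0$ for some $f^*\in\F$. Hence
$\tau_{f^*}\le\xi\le1$ and $\E\xi\ge0$. Also, $\tau_f\le\xi+\ga_f$. So, by
Lemma~\ref{lem:key},
\begin{equation}\label{eq:all}
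 -\Phi(\tau_f)\le-\Psi(\xi)+\beta(\E\xi+\ga_f)\quad\text{for all }f\in\F .
\end{equation}

\emph{Step 2.}\quad Take $\kappa=1+\beta$ in \eqref{eq:env}. By \eqref{eq:all},
for every $f$
\begin{align*}
 d_f+\tau_f-\Phi(\tau_f)
 &\le d-(1+\beta)\ga_f+(\xi+\ga_f)-\Psi(\xi)+\beta(\E\xi+\ga_f)\\
 &=d+(1+\beta)\E\xi+(\xi-\E\xi)-\Psi(\xi).
\end{align*}
The last expression does not depend on $f$. In view of \eqref{eq:env2},
\begin{equation}\label{eq:one-up}
 \max_f\big(d_f+\tau_f-\Phi(\tau_f)\big)
 \le\E\max_f\big(d_f+(1+\beta)\tau_f\big)+\xi-\E\xi-\Psi(\xi).
\end{equation}

Next, let $\beta\le1$, and take $\kappa=1$ in \eqref{eq:env}. For every $f$,
\begin{align*}
 d_f+(1-\beta)\tau_f-\Phi(\tau_f)
 &\le d-\ga_f+(1-\beta)(\xi+\ga_f)-\Psi(\xi)+\beta(\E\xi+\ga_f)\\
 &=d+(1-\beta)\xi+\beta\E\xi-\Psi(\xi).
\end{align*}
The last expression has mean $d+\E\xi-\Psi(\xi)$. Again by \eqref{eq:env2},
\begin{equation}\label{eq:one-down}
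 \max_f(d_f+\tau_f)
 \ge\E\max_f\big(d_f+(1-\beta)\tau_f-\Phi(\tau_f)\big)+\xi-\E\xi+\Psi(\xi).
\end{equation}

\emph{Step 3.}\quad Let $Y=(Y_1,\dots,Y_n)$ be an independent copy of
$(X_1,\dots,X_n)$, and let $\E_Y$ denote integration in $Y$ only. For
$k=0,\dots,n$ put
\begin{align*}
 R^\pm_{f,k}&:=\sum_{i>k}\big((1\pm\beta)f_i(Y_i)\pm\Phi(f_i(X_i))\big),\\
 G^\pm_k&:=\E_Y\max_f\Big(c_f+\sum_{i\le k}f_i(X_i)+R^\pm_{f,k}\Big).
\end{align*}
The terms $\Phi(f_i(X_i))$ are nonrandom, so that $G_k^\pm$ is a function of
$X_1,\dots,X_k$. Moreover, $G^\pm_n=\max_f(c_f+S_f)$, while $G_0^+$ and $G_0^-$ are
the expectations in \eqref{eq:up} and \eqref{eq:down}.

Fix $k\ge1$ and the values of $X_1,\dots,X_{k-1}$ and $Y$. Apply \eqref{eq:one-up}
with
\[
 d_f:=c_f+\sum_{i<k}f_i(X_i)+\Phi(\tau_f)+R^+_{f,k}.
\]
The resulting $\xi$ is a measurable function of $X_1,\dots,X_k$ and $Y$, lying
between $\min_f\tau_f$ and $1$. Define $\xi_k:=\E_Y\xi$. By Step~1, the sequence
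$(\xi_k)$ is admissible, and $\xi_k\ge-1$ if $f_k\ge-1$ for all $f$.

With $\E$ and $\Psi$ still referring to $X_k$ alone, one has
$\Psi(\E_Y\xi)\le\E_Y\Psi(\xi)$. This is Jensen's inequality for \eqref{eq:Q} and
H\"older's inequality for \eqref{eq:L}. Therefore, integrating \eqref{eq:one-up} in
$Y$ yields
\[
 G^+_k\le G^+_{k-1}+\xi_k-\E_{k-1}\xi_k-\Psi_{k-1}(\xi_k).
\]
Summing in $k$ gives \eqref{eq:up}.

In the same way, apply \eqref{eq:one-down} with
$d_f:=c_f+\sum_{i<k}f_i(X_i)+R^-_{f,k}$, and again let $\xi_k:=\E_Y\xi$. This yields
\[
 G^-_k\ge G^-_{k-1}+\xi_k-\E_{k-1}\xi_k+\Psi_{k-1}(\xi_k),
\]
whence \eqref{eq:down}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
\emph{Step 1.}\quad Let $r:=\si/\sqrt v\in(0,1]$. Then $\si^2=r^2v$ and $m=(1-r)v$,
so that
\begin{equation}\label{eq:r}
 \frac{\si^2}{r(2-r)}+\frac{2m}{2-r}=v .
\end{equation}
For the triple \eqref{eq:Q}, this says that $\max_fP_f+\beta m=\theta v$. Hence, for
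each $\theta\ge0$, Theorem~\ref{th:path} with $c_f=0$ provides two admissible
sequences for which, respectively,
\begin{equation}\label{eq:dom}
 Z-m\le\theta v+M-A\qquad\text{and}\qquad Z-m\ge-\theta v+M+A .
\end{equation}
In both cases $A=\theta\sum_k\E_{k-1}\xi_k^2$.

\emph{Step 2.}\quad Let $\ell(a):=\ln\E e^{\la\zeta_a}$. The function $\ell$ is
concave on $[0,\infty)$ by \cite[Lemma~3]{hoeffding}. Being also nonnegative, it is
nondecreasing. Take $\theta:=\ell'(v/n)/\la$ and the first sequence in
\eqref{eq:dom}. Since $\xi_k-\E_{k-1}\xi_k\le1$, Lemma~\ref{lem:scalar} gives
\[
 \ln\E_{k-1}e^{\la(\xi_k-\E_{k-1}\xi_k)}\le\ell(\E_{k-1}\xi_k^2)
 \le\ell(v/n)+\la\theta\,(\E_{k-1}\xi_k^2-v/n).
\]
By successive conditioning, $\E e^{\la(M-A)}\le\exp\{n\ell(v/n)-\la\theta v\}$.
Together with \eqref{eq:dom}, this gives the first inequality in \eqref{eq:right}.
The second one follows from Lemma~\ref{lem:scalar} with $a=v/n$.

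\emph{Step 3.}\quad Since $\phi(y)/y^2$ increases on $\R$, every square-integrable
$U\le1$ satisfies
\begin{equation}\label{eq:super}
 \ln\E e^{\la(U-\E U)}\le\E e^{\la U}-1-\la\E U\le\phi(\la)\E U^2 .
\end{equation}
Under the condition of part (II), take $\theta:=\phi(\la)/\la$ and the second
sequence in \eqref{eq:dom}. Applying \eqref{eq:super} conditionally to $U=-\xi_k$,
one gets $\E e^{-\la(M+A)}\le1$. This proves \eqref{eq:left}.

\emph{Step 4.}\quad By \eqref{eq:right},
$\E\phi(\la(Z-m))\le e^{v\phi(\la)}-1$. Divide by $\la^2$ and let $\la\downarrow0$.
Fatou's lemma then gives $\Var Z\le v$. Since $v(\si,m)$ increases in both
arguments, the suprema in (III) do not exceed the stated values.

For the reverse inequalities, fix $\si'\in(0,\si_*)$, and now let $a:=v(\si',m_*)$
and $r:=\si'/\sqrt a$. Thus $(1-r)a=m_*$. For $n>a$, let each $X_i$ be $0$ with
probability $1-a/n$, and otherwise uniformly distributed on $\{1,\dots,n^2\}$. For
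every $n$-element set $J\subseteq\{1,\dots,n^2\}$, define
\[
 g_J(0):=0,\qquad g_J(x):=1\ \text{ for }x\in J,\qquad g_J(x):=r\ \text{ otherwise}.
\]
Let $\F$ consist of the functions $g_J-\E g_J(X_1)$, the same for all $i$. They take
values in $[-1,1]$. For all $J$,
\[
 n\E g_J(X_1)=a\Big(r+\frac{1-r}n\Big),\qquad
 n\E g_J(X_1)^2=a\Big(r^2+\frac{1-r^2}n\Big).
\]
Hence $\si\le\si_*$ for large $n$. Let $B$ be the number of nonzero $X_i$'s. It is
binomial with parameters $n$ and $a/n$. Some $J$ contains all the nonzero sample
values, and so
\[
 Z=B-a\Big(r+\frac{1-r}n\Big),\qquad \E Z=m_*\Big(1-\frac1n\Big),\qquad
 Z-\E Z=B-a .
\]
As $n\to\infty$, one has $\E e^{\la(B-a)}\to e^{a\phi(\la)}$ and $\Var B\to a$. It
remains to let $\si'\uparrow\si_*$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:transfer}]
For the triple \eqref{eq:L}, one has $\la P_f=\ln\E e^{\la S_f}$ and
$\E e^{\la(M-A)}=1$. So, the inequality follows from \eqref{eq:up} with $c_f=0$.

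The construction in Step~4 above makes sense for any $a>0$ and $r\in(0,1)$. As
$n\to\infty$, it gives $\E Z\to(1-r)a$ and
\[
 \ln\E e^{\la Z}\to\la(1-r)a+a\phi(\la),\qquad
 \sup_f\ln\E e^{\la S_f}\to a\phi(\la r).
\]
Thus the coefficient of $\E Z$ must be at least
$\la+\frac{\phi(\la)-\phi(\la r)}{1-r}$, which tends to $\la e^\la$ as $r\uparrow1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:pos}]
\emph{Step 1.}\quad For $p>2$, the function $(\cdot-t)_+^p$ is a positive mixture of
the functions $(\cdot-u)_+^2$ with $u\ge t$. So, let $p=2$. Put
\begin{equation}\label{eq:g}
 g(z):=\frac{\La^2}2\E(z+\EE)_+^2=
 \begin{cases}e^{\La z}&\text{if }z\le0,\\
 1+\La z+\La^2z^2/2&\text{if }z\ge0.\end{cases}
\end{equation}
Both $g$ and $g'$ are increasing and convex, and $g''\le\La g'$. Hence
$g'(z+y)\le e^{\La y}g'(z)$ for $y\ge0$. Integrating in $y\in[0,1]$, one gets
\begin{equation}\label{eq:gen}
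 g(z+1)-g(z)-g'(z)\le\theta g'(z).
\end{equation}

Let $r:=\rho/\sqrt{\bar v}$, and put
\[
 b_k:=\frac{\max_f\E f_k(X_k)^2}{r(2-r)},\qquad \kappa:=1+\frac{2\theta}{2-r}.
\]
Then $\sum_kb_k=b$. As in \eqref{eq:r}, $\bar v-b=2m/(2-r)\in[m,2m]$, and so
$\kappa m=m+\theta(\bar v-b)$.

\emph{Step 2.}\quad With $Y$ as before, let
\[
 G_k:=\E_Y\max_f\Big(\sum_{i\le k}f_i(X_i)+\kappa\sum_{i>k}f_i(Y_i)\Big)-\kappa m .
\]
Then $G_0=0$ and $G_n=Z-\kappa m$. Fix $X_1,\dots,X_{k-1}$ and $Y$, and define $\xi$
by \eqref{eq:env} with $d_f:=\sum_{i<k}f_i(X_i)+\kappa\sum_{i>k}f_i(Y_i)$. Since
$\kappa\ge1$, one has $d_f+\tau_f\le d-\ga_f+\tau_f\le d+\xi$. By \eqref{eq:env2},
\[
 \max_f(d_f+\tau_f)\le\E\max_f(d_f+\kappa\tau_f)+\xi-\kappa\E\xi .
\]
Also, $\E\xi^2\le b_k+\frac2{2-r}\E\xi$, by Lemma~\ref{lem:key} with
$\tau=\tau_{f^*}$ and $\ga=0$. Integrate both inequalities in $Y$, and let
$\xi_k:=\E_Y\xi$,
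\[
 U_k:=\xi_k-\E_{k-1}\xi_k\le1,\qquad a_k:=\frac2{2-r}\E_{k-1}\xi_k\ge0 .
\]
It follows that
\begin{equation}\label{eq:drift}
 G_k\le G_{k-1}+U_k-\theta a_k,\qquad \E_{k-1}U_k^2\le b_k+a_k .
\end{equation}
Thus, any variance in excess of $b_k$ comes with a negative drift.

\emph{Step 3.}\quad Let $g_k(z):=\E g(z+\tPi_{b_{k+1}+\dots+b_n}-t)$. Like $g$, this
function is increasing and convex, has a convex derivative, and satisfies
\eqref{eq:gen}. For $z\in\R$ and $a\ge0$, let
\[
 H(z,a):=\E g_k(W),\qquad W:=z-\theta a+\tPi_{b_k+a}.
\]
Then
\[
 \frac{\partial H}{\partial a}
 =\E\big(g_k(W+1)-g_k(W)-g_k'(W)-\theta g_k'(W)\big)\le0 .
\]
By \eqref{eq:drift} and Lemma~\ref{lem:scalar}, applied conditionally,
\[
 \E_{k-1}g_k(G_k)\le H(G_{k-1},a_k)\le H(G_{k-1},0)=g_{k-1}(G_{k-1}).
\]
Therefore $\E g_n(G_n)\le g_0(0)$, which is \eqref{eq:pos} with $p=2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:missing}]
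Let
\[
 \la:=\ln(1+x/w),\qquad \La:=\la+\frac\eta{10}(1\wedge\la),\qquad
 b':=b+\frac{\eta m}2 .
\]
The logarithmic derivative of $\phi(u)/u=u\int_0^1(1-s)e^{su}\,\dd s$ is at most
$1+1/u$. Hence $\theta=\phi(\La)/\La$ satisfies
$\la\theta\le e^{\eta/5}\phi(\la)\le(1+\eta/4)\phi(\la)$. Put
$y:=x-\theta(\bar v-b)$. Since $\bar v-b\le2m$,
\begin{equation}\label{eq:expo}
 b'\phi(\la)-\la y\le w\phi(\la)-\la x=-wh(x/w).
\end{equation}

Let $g$ be as in \eqref{eq:g}, and let $K(z):=e^{-\la z}g(z)$ and $\mu:=b'e^\la$. Use
Markov's inequality, Theorem~\ref{th:pos} with $p=2$ and $t=y$, and Jensen's
inequality to pass from $b$ to $b'$. This gives
\begin{equation}\label{eq:tilt}
 \PP(Z-m\ge x)\le\E g(\tPi_{b'}-y)
 =e^{b'\phi(\la)-\la y}\,\E K(\Pi_\mu-b'-y).
\end{equation}

For $z\le0$, one has $K(z)=e^{(\La-\la)z}$. For $z\ge0$, one has
$K(z)\le1.21(1+\la z+\la^2z^2/2)e^{-\la z}$, because $\La\le1.1\la$. This majorant is
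decreasing, and its integral over $[0,\infty)$ is $3.63/\la$. So, for every real $u$,
\[
 \sum_{j\in\mathbb Z}K(j+u)\le1+\frac1{\La-\la}+1.21+\frac{3.63}\la
 \le\frac{16}{\eta(1\wedge\la)}\le\frac{16(w+x)}{\eta x},
\]
where the last step uses $1\wedge\la\ge1-e^{-\la}$.

Next, $w\le b+3m\le6b'/\eta$, so that $\mu\ge\eta(w+x)/6$. By Fourier inversion and
the inequality $1-\cos s\ge2s^2/\pi^2$ for $|s|\le\pi$,
\[
 \max_j\PP(\Pi_\mu=j)\le\frac1{2\pi}\int_{-\pi}^\pi e^{-\mu(1-\cos s)}\,\dd s
 \le\sqrt{\frac\pi{8\mu}}\le\sqrt{\frac{3\pi}{4\eta(w+x)}} .
\]
Since $16\sqrt{3\pi/4}<25$, the last expectation in \eqref{eq:tilt} is at most
$25\eta^{-3/2}\sqrt{w+x}/x$. Now \eqref{eq:missing} follows from \eqref{eq:expo}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{augeri} Augeri, F. (2019). A transportation approach to the mean-field
approximation. arXiv:1903.08021.

\bibitem{bennett} Bennett, G. (1962). Probability inequalities for the sum of
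independent random variables. \emph{J. Amer. Statist. Assoc.} \textbf{57}, 33--45.

\bibitem{bentkus} Bentkus, V. (2004). On Hoeffding's inequalities.
\emph{Ann. Probab.} \textbf{32}, 1650--1673.

\bibitem{blm} Boucheron, S., Lugosi, G. and Massart, P. (2000). A sharp concentration
inequality with applications. \emph{Random Structures Algorithms} \textbf{16},
277--292.

\bibitem{bousquet} Bousquet, O. (2002). A Bennett concentration inequality and its
application to suprema of empirical processes. \emph{C. R. Math. Acad. Sci. Paris}
\textbf{334}, 495--500.

\bibitem{cbs} Cesa-Bianchi, N. and Shamir, O. (2011). Efficient online learning via
randomized rounding. \emph{Adv. Neural Inf. Process. Syst.} \textbf{24}.

\bibitem{hoeffding} Hoeffding, W. (1963). Probability inequalities for sums of bounded
random variables. \emph{J. Amer. Statist. Assoc.} \textbf{58}, 13--30.

\bibitem{klein-rio} Klein, T. and Rio, E. (2005). Concentration around the mean for
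maxima of empirical processes. \emph{Ann. Probab.} \textbf{33}, 1060--1077.

\bibitem{ledoux} Ledoux, M. (1997). On Talagrand's deviation inequalities for product
measures. \emph{ESAIM Probab. Statist.} \textbf{1}, 63--87.

\bibitem{marchina18} Marchina, A. (2018). Concentration inequalities for separately
convex functions. \emph{Bernoulli} \textbf{24}, 2906--2933.

\bibitem{marchina19} Marchina, A. (2019). About the rate function in concentration
inequalities for suprema of bounded empirical processes.
\emph{Stochastic Process. Appl.} \textbf{129}, 3967--3980.

\bibitem{massart} Massart, P. (2000). About the constants in Talagrand's concentration
inequalities for empirical processes. \emph{Ann. Probab.} \textbf{28}, 863--884.

\bibitem{positive} Pinelis, I. (2011). Positive-part moments via the Fourier--Laplace
transform. \emph{J. Theoret. Probab.} \textbf{24}, 409--421.

\bibitem{pin-hoeff} Pinelis, I. (2014). On the Bennett--Hoeffding inequality.
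\emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{50}, 15--27.

\bibitem{pin-utev} Pinelis, I. and Utev, S. (1989). Sharp exponential estimates for sums
of independent random variables. \emph{Theory Probab. Appl.} \textbf{34}, 340--346.

\bibitem{rss} Rakhlin, A., Shamir, O. and Sridharan, K. (2012). Relax and randomize:
from value to algorithms. \emph{Adv. Neural Inf. Process. Syst.} \textbf{25}.

\bibitem{rs} Rakhlin, A. and Sridharan, K. (2017). On equivalence of martingale tail
bounds and deterministic regret inequalities. \emph{Proc. Mach. Learn. Res.}
\textbf{65}, 1704--1722.

\bibitem{rio02} Rio, E. (2002). Une in\'egalit\'e de Bennett pour les maxima de
processus empiriques. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{38},
1053--1057.

\bibitem{rio12} Rio, E. (2012). Sur la fonction de taux dans les in\'egalit\'es de
Talagrand pour les processus empiriques. \emph{C. R. Math. Acad. Sci. Paris}
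\textbf{350}, 303--305.

\bibitem{samson} Samson, P.-M. (2007). Infimum-convolution description of concentration
properties of product probability measures, with applications.
\emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{43}, 321--338.

\bibitem{tal95} Talagrand, M. (1995). The missing factor in Hoeffding's inequalities.
\emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{31}, 689--702.

\bibitem{tal96} Talagrand, M. (1996). New concentration inequalities in product spaces.
\emph{Invent. Math.} \textbf{126}, 505--563.

\bibitem{vitale} Vitale, R. A. (1996). The Wills functional and Gaussian processes.
\emph{Ann. Probab.} \textbf{24}, 2172--2178.

\end{thebibliography}

\end{document}
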